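\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{\large\bf GRAVITATIONAL COLLAPSE OF FLUID AND ELASTIC BODIES:\\
NAKED SINGULARITIES AT FIXED EQUATION OF STATE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth stellar data are shown to form strong, globally naked singularities for a wide class of causal equations of state. The class includes realistic fluids with any limiting sound speed strictly between zero and that of light, as well as elastic solids with radial and tangential stresses. The collapse is not self-similar: the core passes through a whole sequence of equilibria in finite time and ends in a static, timelike singularity.
\end{abstract}

\section{Introduction}

Whether a collapsing star can end in a singularity that distant observers see is the question behind Penrose's cosmic censorship conjecture~\cite{Penrose}. Reviewing the spherical case, Jhingan and Magli~\cite{JM} asked that a model be isolated, start from regular data, and obey an equation of state chosen in advance. They expected naked singularities to occur for any such equation of state, and listed the case of general stresses as open.

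The rigorous examples fall into two groups. In the first, the matter carries no radial sound waves. This is the case for dust~\cite{Chr}, for purely tangential stresses~\cite{Tang}, and for the materials of~\cite{GGMP}. In the second, the collapse is self-similar. Guo, Had\v zi\'c and Jang~\cite{GHJ} constructed the Ori--Piran solution~\cite{OP} and obtained from it a naked singularity with smooth asymptotically flat data, for the exactly linear law $p=k\epsilon$ with $k$ sufficiently small. This is the closest earlier theorem. For larger $k$~\cite{Num} and for elastic solids~\cite{RSM}, self-similar collapse has been studied numerically. Treatments of general matter~\cite{DJ} do not fix the equation of state beforehand. Static naked end states have been obtained without a fixed equation of state~\cite{JMN}, or without radial stress~\cite{KHI}.

Our aim is to prove the expectation of~\cite{JM} for materials that become scale invariant at high density and satisfy a few explicit inequalities there. We need neither a small sound speed, nor isotropic stresses, nor exact scale invariance. The solutions describe finite stars with a Schwarzschild exterior.

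The method is to prescribe the central density as a function of time and to integrate the field equations outwards in the radius. No sonic point appears in this problem. Several ingredients have precedents. The approach of fluid equilibria to a singular limit is classical~\cite{Static}. Collapse through a sequence of equilibria was found for fluids in $2+1$ dimensions by Bourg and Gundlach~\cite{BG}, and blow-up by concentration of a static profile is familiar for wave equations~\cite{KST}. Correcting a high order approximation at a singular boundary is the Fuchsian method~\cite{Rendall}. Yang~\cite{Yang} has related central density histories to local solutions for asymptotically stiff fluids. We do not discuss dissipation or departures from spherical symmetry.

\section{Einstein equations as a radial evolution}

We follow the comoving description of~\cite{JM}, with their $\eta$ written as $n^2$:
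\[
ds^2=-e^{2\nu}dt^2+n^{-2}dr^2+Y^2d\Omega^2 .
\]
The label $r$ is the radius of a shell in the reference state of the material, so that $n$ and $q=r/Y$ measure radial and tangential compression. A homogeneous material is given by a smooth positive function $\epsilon=E(n,q)$. Its stresses are $\Sigma=nE_n-E$ and $\Pi=\frac12qE_q-E$. We put
\[
z=1+\frac{\Sigma}{\epsilon},\qquad y=1+\frac{\Pi}{\epsilon},\qquad
c^2=\frac{nE_{nn}}{E_n},\qquad d=\frac{qE_{nq}}{E_n},
\]
where $c$ is the radial sound speed. Isotropy of the material means that $y=z$ whenever $n=q$. For a perfect fluid, $E$ depends only on $\rho=nq^2$.

Take the mass $m$ and the velocity $u$ as additional unknowns, and let $w=(1+u^2-2m/Y)^{1/2}$. With a prime for $\partial_r$ and a dot for $\partial_t$, consider
\begin{equation}\label{radial}
\begin{gathered}
nY'=w,\qquad nm'=4\pi Y^2\epsilon w,\qquad n^2u'=-we^{-\nu}\dot n,\\
wn\nu'=e^{-\nu}\dot u+m/Y^2+4\pi Y\Sigma,\\
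\Sigma'=-(\epsilon+\Sigma)\nu'-2(\Sigma-\Pi)Y'/Y .
\end{gathered}
\end{equation}
A solution of (\ref{radial}) solves the Einstein equations, in the form (6)--(10) of~\cite{JM}, provided that
\[
C_1=\dot Y-e^\nu u,\qquad C_2=\dot m+4\pi Y^2\Sigma e^\nu u
\]
vanish. These constraints propagate in $r$. Indeed, put $D=(mC_1-YC_2)/(wY^2)$. Differentiating the definition of $w$ gives $\dot w=e^\nu un\nu'+D$. Differentiating $Y'$ and $m'$ in time then gives
\begin{equation}\label{prop}
nC_1'=D,\qquad nC_2'=4\pi Y^2\epsilon D-8\pi Yw\Pi\,C_1 .
\end{equation}

We use $\lambda=\log r$ as the evolution variable, and the unknowns
\[
U=(\kappa,\ell,\mu,\zeta,u)=(\log q,\ \log n,\ m/Y,\ \nu+\log E_n,\ u).
\]
We also write $a=e^\sigma=n/q$, $b=4\pi Y^2\epsilon$ and $g=re^{-\nu}/n$. The system (\ref{radial}) becomes
\begin{equation}\label{sys}
\begin{gathered}
\kappa_\lambda=1-\frac wa,\qquad \mu_\lambda=\frac wa(b-\mu),\qquad
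\zeta_\lambda=2\Big(\frac yz-\frac wa\Big),\\
c^2\ell_\lambda=\zeta_\lambda-d\,\kappa_\lambda-\frac{\mu+(z-1)b}{aw}-\frac gw\,u_t,\qquad
u_\lambda=-gw\,\ell_t .
\end{gathered}
\end{equation}
We abbreviate it as $U_\lambda=F(U)+G(U)U_t$, suppressing the dependence on $\lambda$. It is hyperbolic, with symmetrizer $S={\rm diag}(1,w^2c^2,1,1,1)$. Its characteristics have slopes $dt/d\lambda=0,\pm g/c$, while radial light rays have slopes $\pm g$. Static solutions are the solutions of $U_\lambda=F(U)$ with $u=0$.

We shall use the standard theory of such systems~\cite{Majda}. The non-characteristic Cauchy problem is locally well posed in $H^N$, $N\ge2$, and has finite propagation speed. The solution persists, with all the regularity of its data, as long as it stays bounded in $C^1$ within a compact set of states where the system is hyperbolic.

\section{Physical reasonability and the main result}

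Call a state $(n,q)$ \emph{admissible} if $|\Sigma|<\epsilon$, $|\Pi|<\epsilon$ and $0<c^2<1$. Admissible states thus satisfy the dominant energy condition, and radial sound in them is slower than light. We make one assumption at high density and one at ordinary density.

\begin{itemize}
\item[(A)] As $\Lambda\to\infty$, the function $E(\Lambda n,\Lambda q)/E(\Lambda,\Lambda)$ converges in $C^\infty_{\rm loc}$ to a positive function
\[
E_\infty=q^{3\gamma}\phi(a),\qquad \gamma=1+k,\quad 0<k<1 .
\]
The states of $E_\infty$ with $0<a\le1$ are admissible, and satisfy $c\ge c_0>0$, $\Sigma\ge0$ and $2\Pi<\epsilon+\Sigma$.
\item[(B)] Either (solid or liquid) the states $n=q\ge1$ are admissible and $\Sigma(1,1)=0$; or (gas) the material is a perfect fluid with all states admissible, and $p\to0$, $dE/d\rho\to h_0>0$ as $\rho\to0$.
\end{itemize}

For a perfect fluid, (A) says only that $dp/d\epsilon\to k\in(0,1)$ and that its derivatives with respect to $\log\epsilon$ tend to zero. No rate of convergence is required. The ideal neutron gas, the bag model of quark matter, and the polytropes $E=\rho(1+A\rho^k)$ with $A>0$, $0<k<1$, satisfy both assumptions.

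Scale invariant solids are studied in~\cite{ANPR}. An example of a solid satisfying (A) and (B) is
\[
E=k+(nq^2)^{\gamma-\theta}\Big(\frac{n^2+2q^2}{3}\Big)^{3\theta/2},\qquad
0<\theta<\min\Big\{k,\frac{1-k}2\Big\}.
\]
Its limit has $z=\gamma-\theta+3\theta a^2/(a^2+2)$ and $2y=3\gamma-z$. Hence $\max\{1,(1+3k)/2\}<z\le\gamma$ and $k-\theta\le c^2\le k+4\theta/3<1$ for $a\le1$, which gives (A); (B) is immediate. At high density the shear modulus is $\theta\epsilon$, comparable to the energy density.

\begin{theorem}
Let $E$ satisfy {\rm(A)} and {\rm(B)}. There is a constant $\epsilon_0$ with the following property. Let $\epsilon_c(t)\ge\epsilon_0$ be a smooth function on $t<0$ which is constant for $t\le-1$, tends to infinity as $t\to0$, and satisfies
\begin{equation}\label{rate}
|\partial_t^j\log\epsilon_c|\le C_{j,\vartheta}\,\epsilon_c^{\vartheta}
\qquad\text{for all } j\ge1,\ \vartheta>0 .
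\end{equation}
Then there is a spherically symmetric solution of the Einstein equations, describing a star of this material with a Schwarzschild exterior, such that:
\begin{itemize}
\item[\rm(i)] Inside the star the states are admissible, $Y'>0$ and $2m/Y<1$. There is an asymptotically flat spacelike hypersurface ${\cal S}\simeq\mathbb R^3$ on which the data are $C^\infty$ throughout the interior of the star, centre included. The outermost layer of the star is static.
\item[\rm(ii)] For $t<0$ the centre is regular and has density $\epsilon_c(t)$. It reaches $t=0$ in finite proper time.
\item[\rm(iii)] The half line $r=0$, $t\ge0$ is a timelike curvature singularity, at which $m/Y$ and $4\pi Y^2\epsilon$ tend to a constant $\mu_*\in(0,\frac12)$. For some $C,\beta>0$, the solution near it is exactly static in the region $t\ge Cr^\beta$.
\item[\rm(iv)] The outgoing light cone ${\cal N}$ of the point $t=r=0$ reaches future null infinity and is the future Cauchy horizon of ${\cal S}$. Along its generators the singularity is strong in the sense of Tipler.
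\end{itemize}
\end{theorem}

For instance, $\log\epsilon_c$ may equal $1/|t|$ or $\log^2|t|$ near $t=0$. The time $t$ is a regular comoving time on every shell $r>0$. The proof occupies the next section.

\section{Construction and nature of the singularities}

\subsection{Static solutions}

\subsubsection{The regular centre}

Let $x$ be the central value of $\kappa$, and define $\lambda_x$ by $4\pi e^{2\lambda_x-2x}E(e^x,e^x)=1$. Thus $e^{\lambda_x}$ is the size of the core. By (A), $d\lambda_x/dx\to-(1+3k)/2$ as $x\to\infty$, and the higher derivatives are bounded.

Put $\xi=\lambda-\lambda_x$ and $X=(\kappa-x,\sigma,\mu)$. The static equations close on $X$ and take the form $X_\xi=\Phi_x(X,e^{2\xi})$. Here $\Phi_x$ is built from the rescaled function $E(e^xn,e^xq)/E(e^x,e^x)$. It therefore converges in $C^\infty_{\rm loc}$ to the field belonging to $E_\infty$, and has locally bounded $x$-derivatives.

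Isotropy gives $\Phi_x(0,0)=0$, and $\partial_\sigma(y/z)=d/2-1-c^2$ on isotropic states. The linear part $M_x$ of $\Phi_x(\cdot,0)$ is then
\[
(\kappa-x)_\xi=\sigma+\mu,\qquad \sigma_\xi=-3\sigma+{\rm const}\cdot\mu,\qquad \mu_\xi=-\mu .
\]
Its eigenvalues are $0,-3,-1$, so $e^{\xi M_x}$ is bounded for $\xi\ge0$, uniformly for large $x$. It follows that
\[
X(\xi)=\int_{-\infty}^{\xi}e^{(\xi-\xi')M_x}\,(\Phi_x-M_xX)\,d\xi'
\]
is solved by contraction in the norm $\sup e^{-2\xi}|X|$, on a half line independent of $x$. This is the solution with a regular centre, and it is smooth in $(x,r^2)$, see~\cite{RS}. It has bounded $x$-derivatives, and converges as $x\to\infty$ to the regular solution for $E_\infty$.

\subsubsection{The scale invariant material}

We now show that the regular solution for $E_\infty$ converges at large radius to a hyperbolic sink. In this subsection a prime denotes $d/da$. Put
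\[
s=\log Y,\qquad \alpha=\frac{1+3k}{3\gamma},\qquad B=4\pi Y^2q^{3\gamma},\qquad f=a-\frac{\phi}{\phi'} .
\]
Then $b=B\phi$, $z=a\phi'/\phi$, $z+2y=3\gamma$ and $c^2=a\phi''/\phi'$. Also $f'=c^2/z>0$ and $f(1)=k/\gamma$. The stress inequalities in (A) read $z\ge1$ and $2z>1+3k$. The static equations are autonomous:
\begin{equation}\label{stat}
\mu_s=b-\mu,\qquad B_s=3\gamma B\Big(\frac aw-\alpha\Big),\qquad
c^2\sigma_s=3k-\frac{3\gamma f}{w}-\nu_s ,
\end{equation}
where $w^2=1-2\mu$ and $\nu_s=(\mu+(z-1)b)/w^2$.

They have a first integral. Let $P=\phi(a)+(\alpha w-a)\phi'(a)$ and $I=\mu-BP$. Then
\[
\frac{e^\nu}{w}\,YI=\frac{e^\nu}{w}(m+4\pi Y^3\Sigma)-4\pi\alpha\,rY^2e^\nu\,\partial_nE_\infty .
\]
Differentiate the first term using $(\log(e^\nu/w))_s=zb/w^2$ and the last equation of (\ref{radial}), and the second using the equation for $\zeta$. Each has $s$-derivative $(1+3k)Ybe^\nu/w$, so their difference is constant. Hence
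\begin{equation}\label{Ieq}
I_s=-(1+zb/w^2)\,I ,
\end{equation}
and $I=0$ for the regular solution. On $I=0$ we have $\mu=BP=B\phi'\,(\alpha w-f)$, and
\begin{equation}\label{plane}
\mu_s=B\phi'\,(a-\alpha w)=\mu\,\frac{a-\alpha w}{\alpha w-f},\qquad
\nu_s=\frac{\alpha\mu}{w(\alpha w-f)} .
\end{equation}

The regular solution has $\mu>0$. Whenever $a\ge1$ is near $1$, we have $f\ge k/\gamma$, $w<1$ and $\nu_s>0$, so that $\sigma_s<0$. Since $\sigma\to0$ at the centre, $a<1$ along the whole solution.

Next consider
\[
{\cal L}=\int_w^1\frac{dv}{\phi'(\alpha v)}-\frac{B}{3\gamma},\qquad
{\cal L}_s=B\Big(\frac aw-\alpha\Big)\Big(\frac{\phi'(a)}{\phi'(\alpha w)}-1\Big).
\]
Since $\phi$ is strictly convex, ${\cal L}_s\ge0$, with equality only where $a=\alpha w$. As ${\cal L}\to0$ at the centre, ${\cal L}$ is positive. Therefore $B\le3\gamma(1-w)/\phi'(\alpha w)$. Together with $BP=\mu=(1-w^2)/2$, this gives
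\[
\frac{1+w}{2}\le\frac{3\gamma P}{\phi'(\alpha w)} .
\]
Convexity and $z\ge1$ give the two bounds $P\le\phi(\alpha w)\le\alpha w\phi'(\alpha w)$ and $P\le\alpha w\phi'(a)$. Inserting them in turn, we find
\[
w\ge\frac1{1+6k},\qquad \phi'(a)\ge\frac{\phi'(\alpha w)}{1+3k}.
\]
Because $c\ge c_0$, the second inequality implies $a\ge\alpha w(1+3k)^{-1/c_0^2}$. Moreover, once the solution has left the centre, the positivity and growth of ${\cal L}$ keep $\mu$ away from zero, and with it $B=\mu/P$. The forward orbit thus stays in a compact set.

On its limit set ${\cal L}$ is constant, so $a=\alpha w$ there. By (\ref{stat}) and (\ref{plane}) the limit set consists of equilibria. At any one of them $b=\mu=:\mu_*$ and $a=:a_*$. The value $\nu_*=z\mu_*/w^2$ of $\nu_s$ satisfies $z(1+\nu_*)=1+3k$, by the equation $\sigma_s=0$. Hence (A) gives
\begin{equation}\label{nustar}
0<\nu_*<1,\qquad \nu_*\le3k .
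\end{equation}
With $\chi=-\log w$, the linearization within $I=0$ is
\[
\delta\chi_s=\nu_*(\delta\chi+\delta\sigma),\qquad
\delta\sigma_s=-\frac{1+6k}{c^2}\,\delta\chi-(1+2\nu_*)\,\delta\sigma .
\]
Its trace is $-(1+\nu_*)$. Its determinant is $\nu_*[(1+6k)/c^2-1-2\nu_*]$, which is positive by (\ref{nustar}) and $c<1$. The third eigenvalue is $-(1+\nu_*)$, by (\ref{Ieq}). The equilibrium is therefore a hyperbolic sink, and the orbit converges to it. Using $\lambda$ instead of $s$ as the variable does not affect this conclusion.

\subsubsection{The actual material}

Let $Z=(\sigma,\mu,\log b)$, and let $Z_*$ be its value at the sink. At fixed $\lambda$ and $\sigma$ we have $\partial_\kappa\log b=z+2y-2$, which tends to $1+3k$ at high compression. For $Z$ near $Z_*$ and $\lambda$ very negative we may therefore regard $\kappa$ as a function of $(\lambda,Z)$. It has bounded $Z$-derivatives, and tends to infinity as $\lambda\to-\infty$.

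By (A), the static equations become $Z_\lambda=\Psi(Z,\lambda)$, where $\Psi(\cdot,\lambda)$ converges in $C^\infty$ to the scale invariant field as $\lambda\to-\infty$. Choose an inner product adapted to the sink. There are a small ball ${\cal B}$ about $Z_*$ and constants $\beta\in(0,1)$, $\lambda_0<0$ such that, for $\lambda\le\lambda_0$, the ball is forward invariant and
\begin{equation}\label{contr}
\langle\partial_Z\Psi\,v,v\rangle\le-\beta|v|^2\qquad\text{in }{\cal B}.
\end{equation}
By (\ref{nustar}) we may assume that $\nu_s$ stays in a compact subinterval of $(0,1)$ in ${\cal B}$.

Fix a large $L$ such that the regular solution for $E_\infty$ lies inside ${\cal B}$ at $\xi=L$. For all $x$ above some $x_0$, the regular solution for $E$ does so too, and hence remains in ${\cal B}$ up to $\lambda_0$. Denote it by $U^x(\lambda)$, with the normalization $\zeta(\lambda_0)=0$, and put $\epsilon_0=E(e^{x_0},e^{x_0})$. This family has the following three properties, with constants independent of $x\ge x_0$.

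\emph{First}, for $j\ge1$ and $\lambda\le\lambda_0$,
\begin{equation}\label{S1}
|\partial_x^jU^x|\le C_j(1+|\lambda|)\,\Delta,\qquad \Delta=\min\{1,e^{-\beta(\lambda-\lambda_x)}\}.
\end{equation}
For $\xi\le L$, the $x$-derivatives of $(\kappa,\ell,\mu)$ are bounded by Section 4.1.1 and smooth dependence on parameters. For $\xi\ge L$, the derivative $\partial_xZ$ decays like $\Delta$ by (\ref{contr}). Each higher derivative solves the same linear equation with a source that is $O(\Delta^2)$ by induction, so it also decays like $\Delta$. Integrating the equation for $\zeta$ from $\lambda_0$ costs at most a factor $|\lambda|$.

By (\ref{S1}), $U^x$ converges as $x\to\infty$ to a static solution $U^\infty$, with $Z\in{\cal B}$ for all $\lambda\le\lambda_0$. Since $\Psi(Z_*,\lambda)\to0$, inequality (\ref{contr}) shows that $Z\to Z_*$ as $r\to0$ on this solution. We include $x=\infty$ in the family from now on.

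\emph{Second}, the propagator $\Gamma$ of the linear equation $V_\lambda=\partial_UF(U^x)V$ satisfies
\begin{equation}\label{S2}
|\Gamma(\lambda,\lambda')|\le C(1+\lambda-\lambda'),\qquad \lambda'\le\lambda\le\lambda_0 .
\end{equation}
Indeed, the block $(\kappa,\ell,\mu)$ is closed. For $\xi\le L$ its matrix, in the variables $X$, is $M_x+O(e^{2\xi})$, and Gronwall's inequality bounds its propagator. For $\xi\ge L$ we use (\ref{contr}). The $\zeta$ component is an integral of this block, and the $u$ component is constant.

\emph{Third}, after decreasing $\beta$,
\begin{equation}\label{S3}
g\le Cr^\beta .
\end{equation}
To see this, note that $g=Ye^{-\nu}/a$ and $(\log Ye^{-\nu})_\lambda=(w/a)(1-\nu_s)$. The last expression is bounded for $|\xi|\le L$, and has a positive lower bound elsewhere. Integration from $\lambda_0$ gives (\ref{S3}).

Along the family, $b$ is bounded, $q$ is large, and $a$ and $w$ stay in compact subsets of $(0,\infty)$. Let ${\cal T}$ be the set of $(\lambda,U)$ within a small fixed distance of some $U^x(\lambda)$. In ${\cal T}$ the states are admissible, $2\mu<1$, and $S$ is uniformly positive. Moreover $F$, $S$ and $r^{-\beta}G$ are bounded there, together with all their $U$-derivatives.

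\subsection{Collapsing solutions}

\subsubsection{Approximate solutions}

Define $x(t)$ by $E(e^{x},e^{x})=\epsilon_c(t)$, and let
\[
U_0(t,\cdot)=U^{x(t)}\quad(t<0),\qquad U_0(t,\cdot)=U^\infty\quad(t\ge0).
\]
With $\delta=e^{\lambda_{x(t)}}$, condition (\ref{rate}) gives $|\partial_t^jx|\le C_{j,\vartheta}\delta^{-\vartheta}$ for all $j\ge1$ and $\vartheta>0$. By (\ref{S1}),
\begin{equation}\label{U0}
|\partial_t^jU_0|\le C_{j,\vartheta}(1+|\lambda|)\,\delta^{-\vartheta}\min\{1,(\delta/r)^\beta\}.
\end{equation}
At fixed $r$ this tends to zero as $t\to0$. Hence $U_0$ is smooth for all $t$ when $r>0$. For $\vartheta\le\beta$, the right hand side of (\ref{U0}) is also at most $C(1+|\lambda|)r^{-\vartheta}$.

Let ${\cal O}^\omega$ be the class of smooth functions, defined for all $t$ and small $r>0$, which together with all their $t$-derivatives are $O(r^{\omega'})$ for every $\omega'<\omega$, uniformly in $t$. We have just shown that $\partial_tU_0\in{\cal O}^0$. Put $A=\partial_UF(U_0)\in{\cal O}^0$ and
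\[
({\cal K}H)(\lambda)=\int_{-\infty}^\lambda\Gamma(\lambda,\lambda')H(\lambda')\,d\lambda' ,
\]
so that $V={\cal K}H$ solves $V_\lambda=AV+H$ at each fixed $t$. For $\omega>0$, the operator ${\cal K}$ maps ${\cal O}^\omega$ to itself. The bound on $V$ follows from (\ref{S2}), and the bounds on its derivatives follow inductively by differentiating the equation in $t$.

The function $U_0+V$ solves (\ref{sys}) if and only if $V_\lambda=AV+Q(V)$, where
\[
Q(V)=F(U_0+V)-F(U_0)-AV+G(U_0+V)\,\partial_t(U_0+V).
\]
By (\ref{S3}), $Q(0)\in{\cal O}^\beta$. If $V,\hat V\in{\cal O}^\beta$ and $V-\hat V\in{\cal O}^\omega$, the mean value theorem gives $Q(V)-Q(\hat V)\in{\cal O}^{\omega+\beta}$. Define $V_0=0$ and $V_{J+1}={\cal K}Q(V_J)$. Then
\[
V_J\in{\cal O}^\beta,\qquad V_{J+1}-V_J\in{\cal O}^{(J+1)\beta}.
\]
Thus $\tilde U=U_0+V_J$ solves (\ref{sys}) up to the error
\[
R=Q(V_{J-1})-Q(V_J)\in{\cal O}^{(J+1)\beta}.
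\]
Both $V_J$ and $R$ vanish unless $-1\le t\le0$.

\subsubsection{The exact solution}

Write $U=\tilde U+W$. Then (\ref{sys}) becomes
\begin{equation}\label{W}
W_\lambda=G(U)W_t+[F(U)-F(\tilde U)]+[G(U)-G(\tilde U)]\tilde U_t-R .
\end{equation}
Let $\hat\partial=r^{\beta/2}\partial_t$ and, for $N\ge2$,
\[
\|W\|_N^2=\sum_{j\le N}\int\langle S(U)\hat\partial^jW,\hat\partial^jW\rangle\,r^{-\beta/2}dt .
\]
At each $r$ this is uniformly equivalent to the $H^N$ norm in the variable $r^{-\beta/2}t$. We have $G\partial_t=(r^{-\beta/2}G)\hat\partial$, with a coefficient that is bounded in ${\cal T}$. For small $r$ we also have $|\hat\partial^j\tilde U|\le1$ for $1\le j\le N+1$. The commutator of $\partial_\lambda$ with $\hat\partial^j$ is $\frac12j\beta\hat\partial^j$. The usual symmetric hyperbolic energy estimate therefore gives
\begin{equation}\label{energy}
\frac{d}{d\lambda}\|W\|_N\le K_N\|W\|_N+C\,r^{J\beta},
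\end{equation}
as long as $\|W\|_N$ is below a fixed small constant. The constant $K_N$ depends only on $N$ and on the bounds in ${\cal T}$, and \emph{not on $J$}. Likewise, the $\|\cdot\|_0$ norm of the difference of two such solutions of (\ref{sys}) grows at most like $r^{K_0}$.

Choose $J\beta>\max\{K_0,K_N\}$, and solve (\ref{W}) outwards from $W=0$ at $\lambda=\lambda'$. By (\ref{energy}), the solution exists up to a radius independent of $\lambda'$, and satisfies $\|W\|_N\le Cr^{J\beta}$. The solutions started at $\lambda'<\lambda''$ differ at $\lambda$ by at most $Ce^{K_0(\lambda-\lambda'')}e^{J\beta\lambda''}$. They therefore converge as $\lambda'\to-\infty$.

The same difference estimate shows that the limit $U$ does not depend on $N$ or $J$. By persistence of regularity, $U$ is smooth on a fixed strip $0<r\le r_1$, $t\in\mathbb R$. Since $N$ and $J$ can be taken arbitrarily large,
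\begin{equation}\label{exp}
U-U_0-V_J\in{\cal O}^{(J+1)\beta}\qquad\text{for every }J\ge0 .
\end{equation}
The characteristic slopes are $O(r^\beta)$, and $R$ vanishes for $t\ge0$. Finite propagation speed thus gives $U=U^\infty$ for $t\ge Cr^\beta$.

\subsubsection{The centre and the constraints}

Restrict $t$ to a compact subset of $t<0$. Call a function $U$ or $V$ \emph{regular} if it is smooth in $(t,r)$ up to $r=0$, and its Taylor series in $r$ is odd for the $u$ component and even for the others. The function $U_0$ is regular.

Suppose that $V_J$ is regular and vanishes at $r=0$. Since $g$ is odd, the same is then true of $Q(V_J)$. The matrix $A$ is smooth and even in $r$, does not couple $u$ to the other components, and has eigenvalues $0,0,0,-1,-3$ at $r=0$. The equation $r\partial_rV=AV+Q(V_J)$ therefore determines a unique Taylor series without constant term, and this series has the right parity. By the mapping property of ${\cal K}$, it approximates $V_{J+1}$ to every order, with all $t$-derivatives. The equation then controls the $r$-derivatives, so $V_{J+1}$ is regular.

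By (\ref{exp}) and (\ref{W}), the remainder $W$ and any given number of its derivatives vanish at $r=0$ to an order that grows without bound with $J$. Hence $U$ is regular and agrees with $U_0$ at $r=0$. In particular $n=q$ there, so the metric and the matter fields are smooth in Cartesian coordinates. The central density is $\epsilon_c(t)$.

For fixed $t<0$ we now have $C_1=O(r)$ and $C_2=O(r^3)$. Let ${\cal C}(r)$ be the supremum of $|C_1|+|C_2|/r$ on $(0,r]$. Integrating (\ref{prop}) gives ${\cal C}(r)\le Cr\,{\cal C}(r)$ for small $r$. The constraints therefore vanish near the centre, and by (\ref{prop}) for all $r$. For $t>0$ they vanish near $r=0$ because the solution is static there, and so again for all $r$. They vanish at $t=0$ by continuity. Thus $U$ solves the Einstein equations.

Finally, $\nu(t,0)$ is bounded above. Indeed, on $U^x$ the function $\nu$ increases for $\xi\ge L$, and changes by a bounded amount for $\xi\le L$. The centre therefore reaches $t=0$ in finite proper time, and (ii) is proved.

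\subsubsection{The central singularity}

For $t\ge0$, equation (\ref{exp}) shows that $Z\to Z_*$ and $u\to0$ as $r\to0$. Thus $\mu$ and $b$ tend to $\mu_*$, and
\[
R_{\mu\nu}R^{\mu\nu}=64\pi^2(\epsilon^2+\Sigma^2+2\Pi^2)
\]
diverges like $Y^{-4}$.

Radial light rays obey $dt/dr=\pm g/r$. Both $g/r$ and its $t$-derivative are $O(r^{\beta/2-1})$, which is integrable at $r=0$. Each point of the line $r=0$ therefore emits exactly one outgoing ray and receives exactly one ingoing ray, so the singularity is timelike. This proves (iii).

Let ${\cal N}$ be the outgoing ray from $t=r=0$, with affine parameter $\tau$ and tangent $K$. Raychaudhuri's equation reads $Y_{\tau\tau}=-\frac12Y\,{\rm Ric}(K,K)$, and gives
\[
-\frac{YY_{\tau\tau}}{Y_\tau^2}=\frac{zb}{(w+u)^2}\longrightarrow\nu_*\qquad(r\to0).
\]
Hence $Y_\tau=Y^{-\nu_*+o(1)}$, and the singularity lies at a finite value of $\tau$, which we take to be zero. Since $(Y/Y_\tau)_\tau\to1+\nu_*$, we obtain
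\[
\lim_{\tau\to0}\tau^2\,{\rm Ric}(K,K)=\frac{2\nu_*}{(1+\nu_*)^2}>0 .
\]
This is the Clarke--Kr\'olak sufficient condition for a Tipler strong singularity~\cite{CK}.

\subsubsection{The star}

So far the solution is defined only for $r\le r_1$. We complete it by prescribing data along ${\cal N}$. Consider a curve with $dt/d\lambda=g$, parametrized by $s=\log Y$. For a solution of (\ref{sys}), the constraints hold on this curve if and only if
\begin{equation}\label{cone}
\kappa_s=\frac{a}{w+u}-1,\qquad \mu_s=b\,\frac{w-(z-1)u}{w+u}-\mu .
\end{equation}
We may therefore choose $a,u,\nu$ as smooth functions of $s$, and obtain $\kappa$, $\mu$, $r=qY$ and $t$ by integration.

Suppose that the states are admissible and $\mu<\frac12$. The curve is non-characteristic for (\ref{sys}), because $c<1$. The Cauchy problem thus has a smooth solution on both sides of any compact piece of it, and the constraints propagate by (\ref{prop}). By local uniqueness, this solution agrees with the core where the data agree. It is static where $u=0$ and the data obey the static equations; the choice of $\nu$ only reparametrizes $t$. It remains to choose $a$ and $u$ so that the curve ends in a static layer with a free surface.

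\emph{Solid or liquid.} Fix $q_1$ so large that, for $q\ge q_1/2$ and $a_*/2\le a\le1$, the states are admissible and close to those of $E_\infty$. Then fix $a_1<1$ so close to $1$ that the states $(a_1q,q)$ with $1\le q\le q_1$ are admissible, and have $\Sigma>0$ for $q\ge q_1/2$. Since $\Sigma(1,1)=0$ and $\Sigma_n>0$, we have $\Sigma(a_1,1)<0$.

Follow the core solution along ${\cal N}$ to a point very near the singularity. Over a short interval of $s$, change the free data to $u=0$ and $a=a_*/2$, and then hold them fixed. This hardly changes $\kappa$ and $\mu$, and it makes $b<\mu_*$. As long as $\mu$ does not exceed $\mu_*$ by more than a small amount, $a/w\le2\alpha/3$. For $q\ge q_1$ this gives
\[
(\log b)_s=2+(z+2y)\Big(\frac aw-1\Big)\le-\frac{\gamma\alpha}2,\qquad -1\le\kappa_s\le-\frac13 .
\]
Since $\mu_s=b-\mu$, the bound on $\mu$ persists, and $b$ and $\mu$ decay exponentially until $q=q_1$. This stage lasts as long as we please if we start close enough to the singularity. We may thus assume that $\mu$ and $Y$ are arbitrarily small at its end.

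Now raise $a$ to $a_1$ over a short interval, and hold it there. While $\mu$ is small, $\kappa_s\le-(1-a_1)/2$. So $q$ would reach $1$ within a fixed length of $s$, over which $Y$, $b$ and $\mu$ do stay small. Before that happens, $\Sigma$ vanishes at some $s_b$. Let $v_b$ be the value of $(\kappa,\mu)$ there.

To make the last layer static, take $v$ in a small closed ball about $v_b$. Let $a_v(s)$ belong to the static solution with $(\kappa,\mu)=v$ and $\Sigma=0$ at $s_b$. Replace $a_1$ by $(1-\Theta)a_1+\Theta a_v$, where $\Theta$ rises smoothly from $0$ to $1$ on $[s_b-2\vartheta,s_b-\vartheta]$. The resulting value of $(\kappa,\mu)$ at $s_b$ is continuous in $v$, and lies within $O(\vartheta)$ of $v_b$. For small $\vartheta$, Brouwer's theorem gives a $v$ for which it equals $v$. By backward uniqueness for (\ref{cone}), the data are then those of the static solution on $[s_b-\vartheta,s_b]$.

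\emph{Gas.} Let $h=dE/d\rho$ be the enthalpy. Start again near the singularity. Over a short interval, make $u=0$ and lower $a$ until $\log(h/h_0)<\mu_*/4$. Over another short interval, switch on the static equation for $a$ with a smooth cutoff.

From then on $he^\nu$ is constant, $\nu_s\ge\mu/w^2$ and $\mu_s\ge-\mu$. If the solution continued for all $s$, then $\nu$ would increase by at least $\mu_*/2$, and $h$ would fall below $h_0$. If $w$ tended to zero at a finite $s$, then $\nu$ would diverge, because $w^2$ is Lipschitz in $s$; this is also impossible. So the pressure vanishes at a finite radius, where $2m<Y$.

\emph{Matching and the initial surface.} In both cases we have a static outer layer whose boundary has $\Sigma=0$ and $0<2m<Y$. It matches to the Schwarzschild metric of mass $m$, with continuous first and second fundamental forms. The ray ${\cal N}$ crosses this layer and continues to future null infinity. Our spacetime is the union of the core, a neighbourhood of ${\cal N}$, the static layer and the exterior.

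Define ${\cal S}$ by
\[
t(0)=-t_0,\qquad \frac{dt}{dr}=\Theta(r)\,\frac gr ,
\]
where now $\Theta$ is smooth, $0\le\Theta<1$, and $\Theta=0$ near $r=0$. This hypersurface is spacelike, is smooth at the centre, and lies to the past of ${\cal N}$. Take $t_0$ small, and $\Theta$ close to $1$ outside a small neighbourhood of $r=0$. By continuous dependence, ${\cal S}$ stays close enough to ${\cal N}$ to lie in the spacetime until it enters the static layer. From there, continue it as a spacelike hypersurface that ends as a static Schwarzschild slice.

The whole region between ${\cal S}$ and ${\cal N}$ belongs to the spacetime. Past directed causal curves starting in it cannot reach the singular line, and so they meet ${\cal S}$. The generators of ${\cal N}$, on the other hand, come from the singularity. Hence ${\cal N}$ is the Cauchy horizon of ${\cal S}$, and it meets null infinity at a finite retarded time. This establishes (i) and (iv), and with them the theorem.

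\section{Discussion: a staircase of equilibria}

The mechanism rests on two properties of static stars. Their outer parts forget the central density at a power rate, and signals leave the singular limit in finite time. The first makes the infinite sequence of equilibria, seen from any fixed shell, a path of finite length which can be travelled smoothly. The second makes the inertial terms small near the centre. Neither property needs a small pressure or an exact symmetry of the equation of state. This is why the same proof covers neutron matter, quark matter and solids, and produces a free function's worth of naked singularities for each of them.

The result has definite limits. It does not cover every equation of state. In particular it excludes the stiff fluid, for which $\nu_*=1$, and solids so rigid that the inequalities in (A) fail. Nor does it show that the singularities are stable, or generic in the sense of~\cite{JM}, where the initial density is held fixed and only the velocity is varied. Our data are specially prepared, and we expect small perturbations to destroy the quasi-static motion.

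What the theorem does show is that, throughout this class of materials, smoothness of the data, the dominant energy condition and subluminal radial sound do not prevent a star from forming a strong singularity visible from infinity. Any censorship theorem for such stars must exclude some of their smooth initial data.

\end{document}
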